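# Free trade over diffuse subalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dykema's free trade theorem identifies certain free subproducts of II₁ factors with ordinary free products of amplifications. There, each attached algebra meets the base only in the multiples of one projection. We prove the same formula when the attached algebras are glued along diffuse subalgebras generated by any independent family of words. The main step is a simultaneous free complementation theorem. It shows in particular that every maximal cyclic subgroup of $F_n$ generates a freely complemented masa in $L(F_n)$, answering a question of Boutonnet and Popa.

## 1. Introduction

Von Neumann algebras carry specified faithful normal tracial states, and all embeddings preserve them. We identify group elements with their canonical unitaries and write $K=L(F_\infty)$. If $M$ and $M'$ both contain $A$, possibly non-unitally, a map $\theta:M\to M'$ is *inner on $A$* if $\theta|_A=\operatorname{Ad}u|_A$ for a unitary $u\in M'$. For isomorphisms, this property passes to compositions and inverses.

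### Previous results

Dykema [D2] defined the free subproduct $N*_\iota[t_\iota,Q_\iota]$ by attaching each $Q_\iota$ freely to a II₁ factor $N$ under a projection $p_\iota$ of trace $t_\iota$. His free trade theorem [D2, Theorem 5.5] concerns II₁ factors $Q_\iota$ attached to $N*L(F_r)$. It allows $[t_\iota,Q_\iota]$ to be replaced by $[s_\iota,Q_\iota^{s_\iota/t_\iota}]$, provided that $r$ changes by $\sum(t_\iota^2-s_\iota^2)$ and stays nonnegative. Superscripts denote amplifications. When $\sum t_\iota^2=\infty$, the theorem gives
$$
N*_\iota[t_\iota,Q_\iota]\;\cong\;N*\big(*_\iota Q_\iota^{1/t_\iota}\big).\tag{1}
$$

Dykema also showed that (1) holds for all countably infinite families exactly when the free group factors are isomorphic. OpenAI [O] proved in 2026 that they are. Shlyakhtenko [S2] strengthened this to C\*-algebras, using isomorphisms that fix one generator and unitarily conjugate another. Thus (1) is now known without the divergence condition.

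We replace the intersection $\mathbb Cp_\iota$ by a diffuse algebra. This leads to the question of whether $W^*(w)\subset L(F_n)$ is freely complemented when $\langle w\rangle$ is maximal cyclic [BP, Remark 1.4(2)]; see also [BDH]. The answer is trivially yes for primitive words. Shlyakhtenko [S1] proved it for the commutator in $F_2$, and deduced that the factors of closed orientable hyperbolic surface groups are free group factors. To my knowledge, the question for general words was open.

### The construction

Let $M_0$ be a tracial algebra. For each $\iota\in I$, take a projection $p_\iota\in M_0$ of trace $t_\iota>0$, a subalgebra $B_\iota\subset p_\iota M_0p_\iota$ with unit $p_\iota$, and a tracial algebra $Q_\iota$ containing $B_\iota$ unitally. Define
$$M_0[B_\iota\subset Q_\iota]_{\iota\in I}$$
to be the free product, amalgamated over $M_0$, of the algebras
$$M_0*_{B_\iota\oplus\mathbb C(1-p_\iota)}\big(Q_\iota\oplus\mathbb C(1-p_\iota)\big).$$
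When every $B_\iota=\mathbb Cp_\iota$, this is Dykema's free subproduct [D2, Proposition 3.1 and Remark 3.2].

Let $Q$ be of type II₁, not necessarily a factor, and let $0<t\le1$. Put $Q^{1/t}=f(M_n(\mathbb C)\otimes Q)f$, where $f\ge e_{11}\otimes1$ is a projection of constant centre-valued trace $1/(nt)$. We regard $Q$ as a corner of $Q^{1/t}$ of trace $t$.

Let $\Gamma=G_1*\dots*G_d$ be a free product of countable groups. A family $(w_i)$ in $\Gamma$ is **independent** if no $w_i$ is conjugate into any $G_j$, and
$$g\langle w_i\rangle g^{-1}\cap\langle w_l\rangle\ne\{1\}\quad\Longrightarrow\quad i=l\ \text{ and }\ g\in\langle w_i\rangle.$$
The family may be empty or infinite.

### New results

**Theorem A.** *Let $M_0=N_1*\dots*N_d$, $d\ge1$, be a II₁ factor. Let $L(G_j)\subset N_j$ unitally, and put $\Gamma=G_1*\dots*G_d$. Let $I=I_0\sqcup I_1$, where:*

- *for $\iota\in I_0$, $B_\iota=\mathbb Cp_\iota$ with $p_\iota\in M_0$ any nonzero projection;*
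- *for $\iota\in I_1$, $B_\iota=p_\iota W^*(w_\iota)$ with $p_\iota\in W^*(w_\iota)$ a nonzero projection, and $(w_\iota)_{\iota\in I_1}$ is independent in $\Gamma$.*

*If $I_1\neq\emptyset$, assume that two of the $G_j$ contain elements of infinite order. Then, for all algebras $Q_\iota\supset B_\iota$ of type II₁,*
$$M_0[B_\iota\subset Q_\iota]_{\iota\in I}\;\cong\;M_0*\big(*_{\iota\in I}Q_\iota^{1/t_\iota}\big).$$
*The isomorphism is the identity on $N_1$ and is inner on every $N_j$ and every $Q_\iota$.*

The case $d=1$, $I_1=\emptyset$ gives Dykema's theorem without its numerical restrictions (Section 6). The new content is the case $I_1\ne\emptyset$. For example, for II₁ factors $N_1,N_2,Q$ and Haar unitaries $a\in N_1$, $b\in N_2$,
$$(N_1*N_2)*_{W^*(ab)}Q\cong N_1*N_2*Q,$$
however $W^*(ab)$ is embedded in $Q$. When the $p_\iota$ equal $1$, independence is also necessary (Section 7).

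Theorem A rests on the following result.

**Theorem B.** *Let $\Gamma=G_1*\dots*G_d$, where two of the countable groups $G_j$ contain elements of infinite order. Let $(w_i)_{i\in I}$ be independent. Let $(c_i)_{i\in I}$ be part of a free basis of $F_\infty$, omitting infinitely many basis elements. Then there is an isomorphism*
$$\theta:L(\Gamma)\to L(\Gamma)*K$$
*that is inner on every $L(G_j)$ and sends every $w_i$ to a unitary conjugate of $c_i$.*

**Corollary C.** *Let $2\le n<\infty$. Suppose that $(w_i)_{i\in I}$, with $|I|\ge2$, generate pairwise non-conjugate maximal cyclic subgroups of $F_n$. Then there are unitaries $v_i\in L(F_n)$ such that the $v_iw_iv_i^*$ are free and generate $L(F_n)$. In particular, whenever $\langle w\rangle$ is maximal cyclic, $L(F_n)=W^*(w)*W^*(v)$ for some Haar unitary $v$.*

The family in Corollary C may represent all conjugacy classes of maximal cyclic subgroups at once.

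**Corollary D.** *Let $\Lambda$ be the fundamental group of a finite graph of finitely generated free groups, at least one of them nonabelian, with infinite cyclic edge groups. If $\Lambda$ is word-hyperbolic or a limit group, then $L(\Lambda)\cong L(F_\infty)$.*

### Method and credit

The polynomial flows of Lemma 2 and the long-word argument of Lemma 7 and Proposition 8 are adapted from [O]. The flows in turn go back to Voiculescu [V2]. The limiting scheme in Section 5 follows [S1, O, S2], and implementing unitaries are tracked as in [S2].

The additional difficulty here is to control prescribed words *exactly*, up to unitary conjugacy. For this we use infinitely supported cocycles. Lemma 1 provides them, and Lemmas 3 and 4 show that they still generate automorphisms. We prove the adapted statements in full and assume no result of [O, S1, S2].

## 2. A spectral gap on the Bass–Serre tree

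Let $V$ be a $\Gamma$-module and $h=(h_1,\dots,h_d)\in V^d$. There is a unique map $D^h:\Gamma\to V$ with
$$D^h(gg')=D^h(g)+gD^h(g'),\qquad D^h(g)=(1-g)h_j\quad(g\in G_j).$$
If $g=g_1\cdots g_n$ with $g_r\in G_{j_r}$, then
$$D^h(g)=\sum_r(g_1\cdots g_{r-1}-g_1\cdots g_r)h_{j_r}=:\sum_j\partial_j(g)h_j,\qquad\partial_j(g)\in\mathbb Z\Gamma.\tag{2}$$

For a finite independent family $w_1,\dots,w_m$, define a matrix $J$ over $\mathbb Z\Gamma$ by
$$J(h,k)=\big(D^h(w_i)-(1-w_i)k_i\big)_{i\le m},\qquad(h,k)\in V^d\oplus V^m.$$

**Lemma 1.** *For the left regular module $V=\ell^2\Gamma$, the operator $J$ is onto.*

*Proof.* We have $D^h(gwg^{-1})=gD^h(w)+(1-gwg^{-1})D^h(g)$. Hence conjugating the $w_i$ does not affect surjectivity, and we may assume that they are cyclically reduced. We show that $J^*$ is bounded below.

Let $\mathcal T$ be the Bass–Serre tree with vertex set $\Gamma\sqcup\bigsqcup_j\Gamma/G_j$ and an edge $(x,j)$ from $x$ to $xG_j$. The group $\Gamma$ acts freely on the edges. By (2), the coefficient of $x$ in $\partial_j(g)$ is the signed multiplicity of $(x,j)$ in the geodesic $[1,g]$. The segments $[w_i^n,w_i^{n+1}]$, each of length $\ell_i$ say, form the axis $A_i$ of $w_i$.

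Given $f\in(\ell^2\Gamma)^m$, put $F_i(x)=f_i(x^{-1})$. Regarding oriented segments as 1-chains, we obtain
$$\|J^*f\|^2=\|\Phi\|^2+E^2,$$
where
$$\Phi=\sum_{i,x}F_i(x)\,[x,xw_i],\qquad E^2=\sum_{i,x}|F_i(x)-F_i(xw_i)|^2.$$

Associate the line $xA_i$ to each $\lambda=x\langle w_i\rangle$ in $\bigsqcup_i\Gamma/\langle w_i\rangle$. These lines have two properties.

(a) Each edge lies on at most $n_0=\sum_i\ell_i$ of them, because the action on edges is free.

(b) Lines with distinct labels share at most $r_0=\max_i\ell_i^2$ edges. Indeed, suppose $xA_i$ and $yA_l$ share a segment with more than $\ell_i\ell_l$ edges. For suitable signs, $xw_i^{\pm\ell_l}x^{-1}$ and $yw_l^{\pm\ell_i}y^{-1}$ move the first edge of that segment to the same edge. They are therefore equal. Independence gives $i=l$ and $x\langle w_i\rangle=y\langle w_i\rangle$.

For an edge $e$ on $\lambda\in\Gamma/\langle w_i\rangle$, set $\varphi(\lambda,e)=F_i(x)$, where $x\in\lambda$ is determined by $e\subset[x,xw_i]$. Then $\|f\|\le\|\varphi\|<\infty$, and
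$$\Phi(e)=\sum_{\lambda\ni e}\pm\varphi(\lambda,e).$$
The discrete gradient of $\varphi$ along the lines has $\ell^2$ norm $E$.

Fix a root of $\mathcal T$. The *top* of a line is its vertex nearest the root. Call $(\lambda,e)$ *shallow* if $e$ is among the first $r_0$ edges on either side of the top of $\lambda$, and *deep* otherwise. Write $\varphi=\varphi_{\rm sh}+\varphi_{\rm deep}$ accordingly.

If $(\lambda,e)$ is deep, then $\lambda$ contains $e$ and the next $r_0$ edges towards the root. By (b), each edge is therefore deep on at most one line. With (a), this gives
$$\|\varphi_{\rm deep}\|\le\|\Phi\|+\sqrt{n_0}\,\|\varphi_{\rm sh}\|.$$

For $\psi\in\ell^2\mathbb Z$, telescoping $|\psi|^2$ gives $\sup|\psi|^2\le2\|\psi\|\|\nabla\psi\|$. Apply this on each line, sum, and use Cauchy–Schwarz:
$$\|\varphi_{\rm sh}\|^2\le4r_0\|\varphi\|E.$$
With $C=2\sqrt{r_0}(1+\sqrt{n_0})$, we conclude that
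$$\|\varphi\|\le\|\Phi\|+C\sqrt{\|\varphi\|E}\le\|\Phi\|+\tfrac12\|\varphi\|+\tfrac12C^2E.$$
Thus $\|f\|\le2\|\Phi\|+C^2E$. ∎

Consequently $\Delta=JJ^*$ is invertible, and $J^+=J^*\Delta^{-1}$ is a bounded right inverse of $J$. These operators preserve real vectors. When $m=0$, we set $J=J^+=0$.

## 3. Flows

In Sections 3 and 4, let $M=L(\Gamma*\langle c\rangle)$ with $\langle c\rangle\cong\mathbb Z$. Put $S=\arg c$, so that
$$S=S^*,\qquad\tau(S)=0,\qquad\|S\|\le\pi,\qquad e^{\mathrm iS}=c.$$
The normal closure of $c$ is freely generated by the elements $gcg^{-1}$, $g\in\Gamma$. Let $P$ be its von Neumann algebra. It is generated by the free family $S_g=gSg^{-1}$.

Free centred self-adjoint elements satisfy Voiculescu's inequality [V1]
$$\Big\|\sum x_r\Big\|\le\max\|x_r\|+2\Big(\sum\|x_r\|_2^2\Big)^{1/2}.$$
Hence $s(\xi)=\sum_g\xi(g)S_g\in P$ is defined for every $\xi\in\ell^2_{\mathbb R}\Gamma$, and
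$$\|s(\xi)\|\le3\pi\|\xi\|,\qquad g\,s(\xi)g^{-1}=s(g\xi).\tag{3}$$
We view $\mathbb R\Gamma$ as a subspace of $\ell^2_{\mathbb R}\Gamma$, so that $s(1)=S$.

Call $h\in(\ell^2_{\mathbb R}\Gamma)^d$ *integrable* if there is a pointwise $\|\cdot\|_2$-continuous one-parameter group $(\beta_t)$ of automorphisms of $M$ that fixes $S$ and satisfies
$$\beta_t(g)=g+\mathrm i\int_0^t\beta_r\big(s(D^h(g))\,g\big)\,dr\qquad(g\in\Gamma).\tag{4}$$
Let $\mathcal G$ be the group of automorphisms $\beta$ of $M$ with $\beta(S)=S$ and $\beta(P)=P$.

**Lemma 2.** *Every $h\in(\mathbb R\Gamma)^d$ is integrable, with $\beta_t\in\mathcal G$.*

*Proof.* The algebra $\mathcal A$ generated by $\Gamma$ and $S$ is the algebraic free product of the $\mathbb CG_j$ and $\mathbb C[S]$. Define a \*-derivation of $\mathcal A$ by $\delta(S)=0$ and $\delta(g)=\mathrm i[s(h_j),g]$ for $g\in G_j$. For all $g\in\Gamma$,
$$\delta(g)=\mathrm i\,s(D^h(g))g,\qquad\delta(S_g)=\mathrm i[s(D^h(g)),S_g].$$

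We first show that $\tau\circ\delta=0$. Let $P_0$ be the algebra generated by the $S_g$. The spaces $P_0g$ span $\mathcal A$ and are $\delta$-invariant, and $\tau$ vanishes on $P_0g$ for $g\neq1$. On a given element of $P_0$, $\delta$ is a finite linear combination of derivations that send one $S_g$ to $\mathrm i[S_x,S_g]$ and kill the other generators. Such a derivation is the derivative at $0$ of the substitution $S_g\mapsto e^{\mathrm itS_x}S_ge^{-\mathrm itS_x}$. This substitution preserves the joint distribution of the free family, so $\tau\circ\delta=0$.

Consider monomials in the letters $S/\pi$ and $g\in\bigcup_jG_j$. There are constants $b,C\ge1$ such that $\delta$ sends each letter to a combination of monomials of length at most $b+1$, with coefficients of total absolute value at most $C$. A monomial $x$ of length $\ell$ therefore satisfies
$$\|\delta^nx\|\le C^n\,\ell(\ell+b)\cdots(\ell+(n-1)b).$$
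So $\beta_t(x)=\sum_nt^n\delta^n(x)/n!$ converges absolutely for all $x\in\mathcal A$ and $|t|<1/(bC)$.

By the Leibniz rule, $\beta_t$ is a \*-homomorphism. It preserves the trace, so it extends normally to $M$. Rearranging the double series gives $\beta_t\beta_r=\beta_{t+r}$ for small $t,r$. Hence these maps extend to a one-parameter automorphism group satisfying (4). It preserves $P$ because $\delta(P_0)\subset P_0$. ∎

For a finite set $\Sigma\subset\bigcup_jG_j$, put
$$|\beta-\gamma|_\Sigma=\max_{g\in\Sigma}\|\beta(g)-\gamma(g)\|_2.$$
Let $\mathcal E$ be the space of all $\xi\in\ell^2_{\mathbb R}\Gamma$ for which there are $\Sigma$ and $C$ with
$$\|\beta(s(\xi))-\gamma(s(\xi))\|_2\le C|\beta-\gamma|_\Sigma\qquad\text{for all }\beta,\gamma\in\mathcal G.\tag{5}$$

**Lemma 3.** *The space $\mathcal E$ is an $\mathbb R\Gamma$-submodule containing $\mathbb R\Gamma$. For every finite independent family, $J^+(\mathcal E^m)\subset\mathcal E^{d+m}$.*

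*Proof.* For $\beta\in\mathcal G$, let $\pi_\beta(g)=\operatorname{Ad}\beta(g)$, acting on $L^2(P)\ominus\mathbb C$. Given $a\in\mathbb R\Gamma$, telescoping the words in its support gives $\Sigma$ and $C$ such that
$$\|\pi_\beta(a)x-\pi_\gamma(a)x\|_2\le C\|x\|\,|\beta-\gamma|_\Sigma\qquad(x\in P\ominus\mathbb C).\tag{6}$$
Since $\beta(s(a\xi))=\pi_\beta(a)\beta(s(\xi))$, estimates (3) and (6) show that $\mathcal E$ is a submodule. It contains $1$ because $\mathcal G$ fixes $S$.

It remains to show that $f=\Delta^{-1}y$ lies in $\mathcal E^m$ whenever $y$ does. The group $\Gamma$ permutes the basis $(gcg^{-1})_g$ freely, so it also acts freely on the nontrivial reduced words in that basis. Thus $\pi_{\rm id}$ is a multiple of the regular representation. So is $\pi_\beta=\beta\pi_{\rm id}\beta^{-1}$. The matrix $\Delta_\beta=\pi_\beta(\Delta)$ is therefore invertible, and
$$\|\Delta_\beta^{-1}\|=\|\Delta^{-1}\|\qquad\text{for every }\beta\in\mathcal G.$$

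Put $X_\beta=\beta(s(f))$, coordinatewise. Then $\Delta_\beta X_\beta=\beta(s(y))$, and hence
$$\Delta_\beta(X_\beta-X_\gamma)=\beta(s(y))-\gamma(s(y))+(\Delta_\gamma-\Delta_\beta)X_\gamma.$$
By (3), the coordinates of $X_\gamma$ have *operator* norm at most $3\pi\|f\|$. The entries of $\Delta$ lie in $\mathbb Z\Gamma$. So (5) for $y$, together with (6), bounds the $L^2$ norm of the right side by $C|\beta-\gamma|_\Sigma$ for suitable $C,\Sigma$. Applying $\Delta_\beta^{-1}$ proves (5) for $f$. ∎

**Lemma 4.** *Every $h\in\mathcal E^d$ is integrable.*

*Proof.* Choose finitely supported $h^n\to h$, with flows $\beta^n_t$ from Lemma 2. Let $\Sigma$ be any finite set large enough that (5) holds for all the $h_j$. For $g\in\Sigma\cap G_j$,
$$\beta_t^n(g)=g+\mathrm i\int_0^t\big[\beta^n_r(s(h_j^n)),\beta^n_r(g)\big]\,dr.$$
Replacing $h^n_j$ by $h_j$ changes the integrand by at most $6\pi\|h^n-h\|$. Put $u(t)=|\beta^n_t-\beta^{n'}_t|_\Sigma$. By (3) and (5),
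$$u(t)\le C\Big|\int_0^t\big(u(r)+\|h^n-h\|+\|h^{n'}-h\|\big)\,dr\Big|,$$
with $C$ independent of $n,n'$. By Gronwall's inequality, $u\to0$ locally uniformly as $n,n'\to\infty$.

Since $\Sigma$ can be enlarged arbitrarily, $\beta^n_t(x)$ is $\|\cdot\|_2$-Cauchy, locally uniformly in $t$, for every $x\in\mathcal A$. The maps are $L^2$ isometries, so the same holds for every $x\in M$. The limits $\beta_t$ are trace-preserving \*-endomorphisms fixing $S$, and they are continuous in $t$. The group law and (4) pass to the limit. In particular, $\beta_t$ has inverse $\beta_{-t}$. ∎

**Lemma 5.** *Let $h$ be integrable, with flow $\beta$.*

1. *For every $w\in\Gamma$, $\ \|\beta_1(w)-cw\|\le3\pi\|D^h(w)-1\|$.*
2. *There are unitaries $U(k)\in M$, for $k\in\ell^2_{\mathbb R}\Gamma$, with $U(0)=1$ and $\|U(k)-U(k')\|\le3\pi\|k-k'\|$, such that $\beta_1(g)=U(k)gU(k)^*$ whenever $D^h(g)=(1-g)k$.*

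*Proof.* Derivatives are taken in the strong operator topology on $L^2(M)$. The derivative of $e^{-\mathrm itS}\beta_t(w)$ is
$$\mathrm ie^{-\mathrm itS}\beta_t\big(s(D^h(w)-1)\big)\beta_t(w).$$
Integrating and using (3) proves the first assertion.

The path $\beta_t(s(k))$ is bounded, self-adjoint and strongly continuous. The Dyson series therefore gives unitaries $U_t(k)\in M$ with
$$\tfrac{d}{dt}U_t(k)=\mathrm i\beta_t(s(k))U_t(k),\qquad U_0(k)=1.$$
Put $U(k)=U_1(k)$. Differentiating $U_t(k')^*U_t(k)$ gives the norm estimate. If $D^h(g)=(1-g)k$, then $\frac d{dt}\beta_t(g)=\mathrm i[\beta_t(s(k)),\beta_t(g)]$. Hence $U_t(k)^*\beta_t(g)U_t(k)$ is constant. ∎

## 4. Two kinds of small automorphism

Fix an independent family $w_1,\dots,w_m$, with $m\ge0$, and put
$$\mathcal H=\{G_1,\dots,G_d,\langle w_1\rangle,\dots,\langle w_m\rangle\}.$$
An automorphism $\alpha$ of an algebra containing $L(\Gamma)$ is **$(\mathcal H,\varepsilon)$-small** if, on each $H\in\mathcal H$, it is implemented by a unitary $u_H$ with $\|u_H-1\|\le\varepsilon$.

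Under composition the parameters $\varepsilon$ add. Such an $\alpha$ moves a group element of syllable length $\ell$ by at most $2\ell\varepsilon$. Hence, for fixed $y\in L(\Gamma)$, we have $\|\alpha(y)-y\|_2\to0$ as $\varepsilon\to0$, uniformly in $\alpha$.

The first kind of automorphism turns one further word into a free generator.

**Proposition 6.** *Suppose that $w_1,\dots,w_m,w$ is independent. For every $\varepsilon>0$ there is an $(\mathcal H,\varepsilon)$-small $\alpha\in\operatorname{Aut}(M)$ such that $\alpha(w)$ is unitarily conjugate to $cw$.*

*Proof.* Use the matrix $J$ of the enlarged family. The vector $\eta=L^{-1}(1+w+\dots+w^{L-1})$ has $\ell^2$ norm $L^{-1/2}$, and $\eta=1+(1-w)b$ for some $b\in\mathbb R\Gamma$. Put
$$(h,k)=J^+(0,\dots,0,\eta).$$
Its coordinates lie in $\mathcal E$ by Lemma 3. Choose $L$ so large that $3\pi\|(h,k)\|\le\varepsilon$.

Set $\zeta=b+k_{m+1}$ and $\tilde h_j=h_j-\zeta\in\mathcal E$. Since $D^{\tilde h}(g)=D^h(g)-(1-g)\zeta$, we have
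$$D^{\tilde h}(w)=1,\qquad D^{\tilde h}(w_i)=(1-w_i)(k_i-\zeta)\quad(i\le m).$$
Let $\beta$ be the flow of $\tilde h$. By Lemma 5, $\beta_1(w)=cw$. Moreover, $\beta_1$ is implemented by $U(h_j-\zeta)$ on $G_j$, and by $U(k_i-\zeta)$ on $\langle w_i\rangle$. All these unitaries are within $\varepsilon$ of $U(-\zeta)$. Take $\alpha=\operatorname{Ad}(U(-\zeta)^*)\circ\beta_1$. ∎

For the second kind, number the free factors so that there are elements $a\in G_1$ and $b\in G_2$ of infinite order.

**Lemma 7.** *There are $w^{(n)}\in\Gamma$ and $T_n\in\mathbb Z\Gamma$ such that $\partial_1(w^{(n)})=T_n(1-a)$ and*
$$\tau\big(1_{[0,C]}(T_n^*T_n)\big)\to0\qquad\text{for every }C>0.$$

*Proof.* We first work in $\langle a\rangle*\mathbb Z^n$, where $\mathbb Z^n$ has basis $z_1,\dots,z_n$. Put
$$g_0=1,\qquad g_k=az_1az_2\cdots az_k,\qquad T=g_0+\dots+g_{n-1}.$$
Then $\tau((T^*T)^r)$ counts the solutions of
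$$g_{k_1}^{-1}g_{l_1}\cdots g_{k_r}^{-1}g_{l_r}=1.\tag{7}$$
The images of $g_1,\dots,g_{n-1}$ in $\mathbb Z^n$ are linearly independent. So in any solution, $(l_s)$ is a rearrangement of $(k_s)$. After discarding $O_r(n^{r-1})$ such tuples, we may assume that $0,k_1,\dots,k_r$ are at mutual distance at least $2$.

In that case the $g_{k_s}$ freely generate a free group. To see this, sort the indices as $0=\kappa_0<\kappa_1<\dots<\kappa_r$, and put
$$q_s=g_{\kappa_{s-1}}^{-1}g_{\kappa_s}=az_{\kappa_{s-1}+1}\cdots az_{\kappa_s}.$$
Each $q_s$ contains at least two letters $a$. A reduced word in the $q_s$ has three kinds of junction.

- At $q_sq_t$, or its inverse, nothing cancels.
- At $q_sq_t^{-1}$ with $s\ne t$, the two last letters merge into a nontrivial element of $\mathbb Z^n$.
- At $q_s^{-1}q_t$ with $s\neq t$, one pair $a^{-1}a$ cancels, and the neighbouring letters merge into a nontrivial element of $\mathbb Z^n$.

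The second $a$ of every block survives. So the $q_s$, and hence the $g_{k_s}$, are free.

For these tuples, (7) holds exactly when the pairing of equal indices is noncrossing. Therefore
$$\tau\big((T^*T/n)^r\big)\to\frac1{r+1}\binom{2r}r.$$
These are the moments of the free Poisson law of rate $1$, which has compact support and no atom at $0$.

For large $L$, the homomorphism $a\mapsto a$, $z_k\mapsto b^{L^k}$ into $\Gamma$ is injective on any prescribed finite set. Choose $L=L(n)$ so that it preserves the first $n$ moments of $T^*T$. Let $w^{(n)}$ and $T_n$ be the images of $g_n$ and $T$. Formula (2) gives $\partial_1(w^{(n)})=T_n(1-a)$. The distributions of $T_n^*T_n/n$ converge weakly to the free Poisson law, which gives the last assertion. ∎

**Proposition 8.** *For every $\varepsilon>0$ there are an $(\mathcal H,\varepsilon)$-small $\alpha\in\operatorname{Aut}(M)$ and an element $w\in\Gamma$ with $\|\alpha(w)-c\|\le\varepsilon$.*

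*Proof.* The operators affiliated with $L(\Gamma)$ form a topological algebra for convergence in measure. In it, $1-a$ and the $1-w_i$ are invertible, because $a$ and the $w_i$ are Haar unitaries. Let $T_n^\dagger$ be the Moore–Penrose inverse of $T_n$. By Lemma 7, $T_n^\dagger\to0$ in measure, and the projections $r_n=T_nT_n^\dagger$ have trace tending to $1$.

Define $z_n=(h,k)$ by
$$h_1=(1-a)^{-1}T_n^\dagger,\qquad h_j=0\quad(j>1),\qquad k_i=(1-w_i)^{-1}\partial_1(w_i)h_1.$$
Then $Jz_n=0$, $D^h(w^{(n)})=r_n$, and $z_n\to0$ in measure. Choose projections $q_n$ with $\tau(q_n)\to1$ such that the coordinates of $z_nq_n$ are bounded and tend to $0$ in norm. Note that $\|r_nq_n-1\|_2\to0$.

View $z_nq_n$ as a vector in $(\ell^2\Gamma)^{d+m}$ and take its real part. For a fixed large $n$, with $w=w^{(n)}$, we obtain a real vector $z=(h,k)$ such that
$$Jz=0,\qquad3\pi\|z\|<\varepsilon,\qquad3\pi\|D^h(w)-1\|<\varepsilon.\tag{8}$$
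If $z'$ is real, finitely supported and sufficiently close to $z$, then $z'-J^+Jz'$ also satisfies (8). By Lemma 3, we may therefore assume that $z\in\mathcal E^{d+m}$.

Let $\beta$ be the flow of $h$. By Lemma 5, $\beta_1$ is $(\mathcal H,\varepsilon)$-small and $\|\beta_1(w)-cw\|\le\varepsilon$. Let $\gamma$ be the automorphism that fixes $\Gamma$ and sends $c$ to $cw^{-1}$. Take $\alpha=\gamma\beta_1$. ∎

## 5. Proof of Theorem B

Identify $I$ with a set of even positive integers, and let $c_1,c_2,\dots$ be a basis of $F_\infty$. In this section, put
$$M_\infty=L(\Gamma)*K,\qquad M_n=W^*(\Gamma,c_1,\dots,c_n).$$
Let $\mathcal H_n$ consist of the $G_j$ and the $\langle w_i\rangle$ with $i\in I$, $i\le n$. Let $\mathcal G_n$ be the group of automorphisms of $M_\infty$ that map $M_n$ onto itself and fix $c_l$ for all $l>n$. We extend automorphisms of $W^*(\Gamma,c_l)$ by fixing the other generators. For $l\le n$, these extensions lie in $\mathcal G_n$.

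**Claim.** *For finite $X\subset M_n$ and $\varepsilon>0$, there is an $(\mathcal H_n,\varepsilon)$-small $\rho\in\mathcal G_n$ such that $X$ lies within $L^2$ distance $\varepsilon$ of $\rho(L(\Gamma))$.*

Approximate $X$ by \*-polynomials in $\Gamma$ and $c_1,\dots,c_n$. It then suffices to find, for any $\eta>0$, an $(\mathcal H_n,\eta)$-small $\rho$ and elements $y_l\in\Gamma$ with $\|\rho(y_l)-c_l\|_2\le\eta$ for $l\le n$.

Apply Proposition 8 successively to $c_1,\dots,c_n$. This gives $(\mathcal H_n,\eta/n)$-small automorphisms $\rho_l$ and elements $y_l$ with $\|\rho_l(y_l)-c_l\|\le\eta/n$. We can also require $\rho_l$ to move $y_1,\dots,y_{l-1}$ by at most $\eta/n$. Since $\rho_1,\dots,\rho_{l-1}$ fix $c_l$, telescoping shows that $\rho=\rho_1\cdots\rho_n$ works. This proves the claim.

Choose increasing finite sets $X_n\subset M_n$ whose union is dense in $L^2(M_\infty)$. Starting from $\theta_0=\mathrm{id}$ and $Y_0=\emptyset$, we construct $\theta_n\in\mathcal G_n$ and increasing finite sets $Y_n\subset L(\Gamma)$ as follows.

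1. Choose $\varepsilon_n<2^{-n}$ so that every $(\mathcal H_0,2\varepsilon_n)$-small automorphism moves $Y_{n-1}$ by at most $2^{-n}$ in $\|\cdot\|_2$.
2. If $n\in I$, use Proposition 6 to choose an $(\mathcal H_{n-1},\varepsilon_n)$-small $\alpha_n\in\mathcal G_n$ with $\alpha_n(w_n)$ unitarily conjugate to $c_nw_n$. Otherwise put $\alpha_n=\mathrm{id}$.
3. Apply the claim to $(\theta_{n-1}\alpha_n)^{-1}(X_n)$ and $\varepsilon_n$, obtaining $\rho_n$. Put $\theta_n=\theta_{n-1}\alpha_n\rho_n$. Choose $Y_n\supset Y_{n-1}$ so that $X_n$ lies within $2^{-n}$ of $\theta_n(Y_n)$.

Let $H\in\mathcal H_n$ and $l>n$. On $H$ we have $\theta_l=\operatorname{Ad}(u_l)\circ\theta_{l-1}$ for a unitary $u_l$ with $\|u_l-1\|\le2^{1-l}$. The products $u_l\cdots u_{n+1}$ converge in norm. Hence
$$\theta_l|_H\ \text{ converges to a unitary conjugate of }\ \theta_n|_H.\tag{9}$$
Taking $n=0$, we see that the $\theta_l$ converge pointwise in $\|\cdot\|_2$ on $L(\Gamma)$. The limit is a trace-preserving embedding $\theta:L(\Gamma)\to M_\infty$ that is inner on each $L(G_j)$.

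By steps 1 and 3, $X_n$ lies within $2^{1-n}$ of $\theta(Y_n)$. The range of $\theta$ is therefore an $L^2$-dense von Neumann subalgebra, so $\theta$ is onto.

Let $n\in I$. By (9), and because $\rho_n$ is inner on $\langle w_n\rangle$, the unitary $\theta(w_n)$ is conjugate to
$$c_n':=\theta_{n-1}(c_nw_n)=c_n\,\theta_{n-1}(w_n).$$
Here $\theta_{n-1}(w_n)$ is a unitary of $M_{n-1}$. So $c_n'$ is a Haar unitary, is free from $M_{n-1}$, and generates $M_n$ together with $M_{n-1}$. Put $c_n'=c_n$ for $n\notin I$. There is then an automorphism of $M_\infty$ that fixes $L(\Gamma)$ and sends every $c'_n$ to $c_n$. Composing $\theta$ with it proves Theorem B. ∎

## 6. Proof of Theorem A

### Formal properties

The algebra $M_0[B_\iota\subset Q_\iota]_\iota$ is generated by $M_0$ and the $Q_\iota$. It is characterized by the condition
$$\tau(x_0q_1x_1\cdots q_nx_n)=0\tag{10}$$
whenever $n\ge1$, $x_s\in M_0$, $q_s\in Q_{\iota_s}\ominus B_{\iota_s}$, and $x_s\perp B_{\iota_s}$ if $\iota_s=\iota_{s+1}$. Indeed, these words and $M_0$ span a dense \*-subalgebra. We use the following standard consequences.

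**(P1)** The algebras $Q_\iota$ can be attached in stages.

**(P2)** If $M_0=A*(*_\iota A_\iota)$ and $B_\iota\subset A_\iota$, then $M_0[B_\iota\subset Q_\iota]_\iota=A*\big(*_\iota A_\iota[B_\iota\subset Q_\iota]\big)$.

**(P3)** Let $\theta:M_0\to M_0'$ be an isomorphism and let $u_\iota\in M_0'$ be unitaries. Embed $B_\iota$ in $M_0'$ by $b\mapsto u_\iota^*\theta(b)u_\iota$. Then $\theta$ extends to an isomorphism $M_0[B_\iota\subset Q_\iota]_\iota\to M_0'[B_\iota\subset Q_\iota]_\iota$ that equals $\operatorname{Ad}u_\iota$ on $Q_\iota$.

**(P4)** $p\,M_0[\mathbb Cp\subset Q]\,p=pM_0p*Q$.

Properties (P1) and (P2) are the associativity rules for amalgamated free products. For (P3), the algebras $\theta(M_0)$ and $u_\iota Q_\iota u_\iota^*$ generate the target and satisfy (10). For (P4), replace each $x_s$ by $px_sp$.

We also use three published facts.

**(F1)** $K^t\cong K$ for all $t>0$ [R]. Also $K*A\cong K$ if $A$ is separable hyperfinite, an interpolated free group factor, or a countable direct sum of such algebras [D1; D2, §1].

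**(F2)** If $N$ is a II₁ factor and $p\in N$ is a nonzero projection, then $p(N*K)p=pNp*C$ with $C\cong K$. This is [D2, Theorem 2.1] combined with (F1). Moreover, every free subproduct with base $N$ is a II₁ factor [D2, Proposition 3.5].

**(F3)** An isomorphism between corners of equal trace in two II₁ factors extends to the factors. Suppose that both factors contain a II₁ factor $N$ unitally, both corners are cut by $p\in N$, and the isomorphism fixes $pNp$ pointwise. Then the extension can be chosen to fix $N$ pointwise [D2, Lemma 2.2].

**Lemma 9.**

1. *In the setting of Theorem B, let $L(G_j)\subset N_j$ and $M_0=*_jN_j$. There is an isomorphism $M_0\to M_0*K$ that is inner on every $N_j$ and sends every $w_i$ to a unitary conjugate of $c_i$.*
2. *If $A$ and $B$ are diffuse, there is an isomorphism $A*B\to A*B*K$ that is the identity on $A$ and is inner on $B$.*

*Proof.* By (P2), attaching the $N_j$ along the $L(G_j)$ turns $L(\Gamma)$ into $M_0$, and turns $L(\Gamma)*K$ into $M_0*K$. Part 1 follows from Theorem B and (P3). For part 2, choose Haar unitaries in $A$ and $B$. Apply part 1 with $\Gamma=\mathbb Z*\mathbb Z$ and $I=\emptyset$, and compose with an inner automorphism. ∎

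Part 2 can also be deduced from [S2].

**Lemma 10.** *Let $Q$ be of type II₁ and let $0<t\le1$.*

1. *If $p\in K$ has trace $t$, there is an isomorphism $K[\mathbb Cp\subset Q]\to K*Q^{1/t}$ that is the identity on $Q$.*
2. *If $N$ is a II₁ factor and $p\in N$ has trace $t$, there is an isomorphism $N[\mathbb Cp\subset Q]\to N*Q^{1/t}$ that is the identity on $N$ and is inner on $Q$.*

*Proof.* (1) Choose a unital copy $R\subset Q$ of the hyperfinite II₁ factor. In the definition of $Q^{1/t}$, take $f\in M_n(\mathbb C)\otimes R$. Then $R_1=f(M_n(\mathbb C)\otimes R)f$ is a unital subfactor of $Q^{1/t}$. It contains $e=e_{11}\otimes1$, and $eR_1e=R$. We have
$$K*Q^{1/t}=(K*R_1)*_{R_1}Q^{1/t}.$$
Since $e$ has central support $1$ in $R_1$, compressing and using (F2) gives
$$e(K*Q^{1/t})e=e(K*R_1)e*_RQ\cong(K*R)*_RQ=K*Q.$$
By (P4) and (F1), the $p$-corner of $K[\mathbb Cp\subset Q]$ is also $K*Q$. Both identifications fix $Q$. Now apply (F3).

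(2) By (P4) and (F2), the $p$-corners of $N[\mathbb Cp\subset Q]$ and $(N*K)[\mathbb Cp\subset Q]$ are $pNp*Q$ and $pNp*K*Q$. Choose $p'\in K$ of trace $t$; it is unitarily conjugate to $p$ in $N*K$. Then
$$
\begin{aligned}
N[\mathbb Cp\subset Q]&\cong(N*K)[\mathbb Cp\subset Q]&&\text{by Lemma 9(2) and (F3)}\\
&\cong N*\big(K[\mathbb Cp'\subset Q]\big)&&\text{by (P3) and (P2)}\\
&\cong N*K*Q^{1/t}&&\text{by part 1}\\
&\cong N*Q^{1/t}&&\text{by Lemma 9(2).}
\end{aligned}
$$
Each isomorphism is the identity on $N$ and is inner on $Q$. ∎

*Proof of Theorem A.* We first attach the algebras indexed by $I_1$, assuming this set is nonempty. Distribute the unused basis elements of $F_\infty$ so that
$$K=*_{\iota\in I_1}\big(K_\iota*W^*(c_\iota)\big),\qquad K_\iota\cong K.$$
Identify $W^*(w_\iota)$ with $W^*(c_\iota)$, and put $A_\iota=(1-p_\iota)W^*(c_\iota)$. Lemma 9(1), (P3) and (P2) give
$$M_0[B_\iota\subset Q_\iota]_{I_1}\cong M_0*\Big(*_{\iota\in I_1}\big(K_\iota*(Q_\iota\oplus A_\iota)\big)\Big).$$
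By (P2), (F1) and Lemma 10(1),
$$K_\iota*(Q_\iota\oplus A_\iota)=\big(K_\iota*(\mathbb Cp_\iota\oplus A_\iota)\big)[\mathbb Cp_\iota\subset Q_\iota]\cong K*Q_\iota^{1/t_\iota}.$$
Since $I_1$ is countable, the copies of $K$ combine into a single copy, which Lemma 9(2) removes. Thus
$$M_0[B_\iota\subset Q_\iota]_{I_1}\cong M':=M_0*\big(*_{\iota\in I_1}Q_\iota^{1/t_\iota}\big).$$
If $I_1=\emptyset$, put $M'=M_0$. In either case $M'$ is a II₁ factor.

By (P1) and (P3), the whole algebra is isomorphic to $M'[\mathbb Cp'_\iota\subset Q_\iota]_{I_0}$, where $\tau(p'_\iota)=t_\iota$. Apply Lemma 10(2) separately to each $\iota\in I_0$. These isomorphisms fix $M'$, so their amalgamated free product is an isomorphism onto $M'*(*_{I_0}Q_\iota^{1/t_\iota})$.

Every step is inner on each $N_j$ and each $Q_\iota$. Composing with an inner automorphism makes the result the identity on $N_1$. ∎

### Recovering Dykema's theorem

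Consider a free scaled product $(N*L(F_r))*_\iota[t_\iota,Q_\iota]$ of II₁ factors, with a nonempty countable index set and $0<t_\iota<\infty$. By [D2, Definition 4.1], it is a free subproduct with base
$$N*A*\big(*_{t_\iota>1}Q_\iota^{1/t_\iota}\big),$$
where $A*K\cong K$ by (F1). Put $Z=*_\iota Q_\iota^{1/t_\iota}$. Theorem A with $d=1$ identifies the free scaled product with $N*A*Z$. Lemma 9(2) then gives
$$N*A*Z\cong N*A*Z*K\cong N*Z*K\cong N*Z,$$
always fixing $N$. The last algebra does not depend on $r$, and it is unchanged by every trade $[t,Q]\mapsto[s,Q^{s/t}]$. This contains both parts of [D2, Theorem 5.5].

## 7. Sharpness and the corollaries

**Independence is necessary.** Suppose that the $w_\iota$ have infinite order, that $p_\iota=1$ for $\iota\in I_1$, and that the conclusion of Theorem A holds. We use the following case of [IPP, Theorem 1.1]. If $C\subset A_1$ is a diffuse unital subalgebra and $u\in A_1*A_2$ is a unitary with $uCu^*\subset A_j$, then $j=1$ and $u\in A_1$.

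It follows that no diffuse unital subalgebra of $Q_\iota$ can be unitarily conjugated into any $N_j$, or into any $Q_\kappa$ with $\kappa\in I_1\setminus\{\iota\}$. So $w_\iota$ is not conjugate into any $G_j$. Likewise, if $g\langle w_\iota\rangle g^{-1}\cap\langle w_\kappa\rangle\ne\{1\}$, then $\iota=\kappa$ and
$$g\in Q_\iota\cap M_0=W^*(w_\iota).$$
Hence $g\in\langle w_\iota\rangle$, and the family is independent.

*Proof of Corollary C.* Write $F_n=\langle x_1\rangle*\dots*\langle x_n\rangle$. Maximal cyclic subgroups of a free group are malnormal, and distinct ones intersect trivially. So the $w_i$ that are not conjugate to any $x_j^{\pm1}$ form an independent family. Apply Theorem B, and merge the unused algebras $W^*(x_j)$ into $K$. This gives unitaries $v_i$ with
$$L(F_n)=\big(*_{i\in I}v_iW^*(w_i)v_i^*\big)*K',\qquad K'\cong K.\tag{11}$$
This much holds for any cardinality of $I$.

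If $|I|\ge2$, let $A$ be one of the factors $v_iW^*(w_i)v_i^*$, and let $B$ be the free product of the others. By Lemma 9(2), there is a unitary $u$ such that $A$ and $uBu^*$ are free and generate $A*B*K'$. This proves the first assertion. For the second, add to $w$ any generator of a non-conjugate maximal cyclic subgroup, and conjugate the resulting decomposition. ∎

*Proof of Corollary D.* At each nonabelian vertex group $F_v$, choose representatives $\langle w_{v,i}\rangle$ for the conjugacy classes of maximal cyclic subgroups that contain incident edge groups. Conjugating the edge maps does not change $\Lambda$, so we may assume that each incident edge group lies in one of these representatives. Replace $F_v$ by
$$F'_v=\big(*_i\langle w_{v,i}\rangle\big)*F_\infty,$$
keeping the edge maps and the other vertex groups. Let $\Lambda'$ be the new fundamental group. By (11), there are isomorphisms $\theta_v:L(F_v)\to L(F'_v)$ that are inner on all incident edge algebras. At the unchanged vertices, take $\theta_v=\mathrm{id}$.

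We first show that $L(\Lambda)\cong L(\Lambda')$. As in [Se], represent both groups by closed path words $g_0t_{e_1}g_1\cdots t_{e_n}g_n$. The relations are $t_{\bar e}=t_e^{-1}$ and $t_e\,j_{\bar e}(z)\,t_e^{-1}=j_e(z)$, where $j_e$ is the edge map at the origin of $e$. Let $u_e$ implement the vertex isomorphism on the image of $j_e$. The assignments
$$g\mapsto\theta_v(g),\qquad t_e\mapsto u_et_eu_{\bar e}^*$$
respect the relations.

A reduced path word with $n\ge1$ is sent to a path operator in which every coefficient between $t_e$ and $t_{\bar e}$ is orthogonal to the corresponding edge algebra. Approximate these coefficients boundedly by group ring elements with the same orthogonality. The normal form theorem then shows that the operator has trace zero. We thus obtain a trace-preserving embedding $L(\Lambda)\to L(\Lambda')$. Since the $\theta_v$ are onto, its range contains every closed path operator, so it is onto.

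Each $F_v'$ splits freely in a way compatible with the edges. Therefore
$$\Lambda'\cong F_\infty*\Lambda_1*\dots*\Lambda_k.$$
Here the $\Lambda_l$ are the fundamental groups of the components of the graph of groups formed by the $\langle w_{v,i}\rangle$, the original cyclic vertex groups, and the original edges. Joining each $\langle w_{v,i}\rangle$ to $F_v$ along itself gives back a decomposition of $\Lambda$, so every $\Lambda_l$ embeds in $\Lambda$.

Each $\Lambda_l$ commensurates an infinite cyclic subgroup. In torsion-free hyperbolic groups and in limit groups, maximal abelian subgroups are malnormal. Hence every $\Lambda_l$ is abelian, and (F1) gives $L(\Lambda)\cong L(\Lambda')\cong K$. ∎

## References

[BDH] N. Boschert, E. Davis and P. Hiatt, *A class of freely complemented von Neumann subalgebras of $L\mathbb F_n$*, arXiv:2411.05136.

[BP] R. Boutonnet and S. Popa, *Maximal amenable MASAs of radial type in the free group factors*, arXiv:2302.13355.

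[D1] K. Dykema, *Free products of hyperfinite von Neumann algebras and free dimension*, Duke Math. J. 69 (1993).

[D2] K. Dykema, *Free subproducts and free scaled products of II₁-factors*, J. Funct. Anal. 194 (2002). Numbering follows arXiv:math/0105115.

[IPP] A. Ioana, J. Peterson and S. Popa, *Amalgamated free products of weakly rigid factors and calculation of their symmetry groups*, Acta Math. 200 (2008).

[O] OpenAI, *An isomorphism of the free group factors*, preprint, 23 September 2026, github.com/openai/math.

[R] F. Rădulescu, *The fundamental group of the von Neumann algebra of a free group with infinitely many generators is $\mathbb R_+\setminus\{0\}$*, J. Amer. Math. Soc. 5 (1992).

[S1] D. Shlyakhtenko, *On the II₁ factors of Fuchsian groups*, arXiv:2609.11074.

[S2] D. Shlyakhtenko, *On the isomorphism of semicircular algebras*, arXiv:2610.19590.

[Se] J.-P. Serre, *Trees*, Springer, 1980.

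[V1] D. Voiculescu, *Addition of certain non-commuting random variables*, J. Funct. Anal. 66 (1986).

[V2] D. Voiculescu, *Cyclomorphy*, Int. Math. Res. Not. (2002).
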